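\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hyp}{\mathbb H^2_{\mathbb C}}
\newcommand{\cl}{\overline{\mathbb H}{}^2_{\mathbb C}}
\newcommand{\PU}{{\rm PU}(2,1)}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\zz}{\mathbf z}
\newcommand{\uu}{\mathbf u}
\newcommand{\nn}{\mathbf n}
\newcommand{\ee}{\mathbf e}
\newcommand{\Cox}{\mathcal C}
\newcommand{\wt}{\widetilde}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title{Wild Knots and Complex Hyperbolic Surface Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
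\keywords{combination theorem, complex hyperbolic manifold, quasi-Fuchsian group, Toledo invariant, wild knot}
\subjclass[2020]{Primary 22E40, 57M50; Secondary 30F40, 32V05}

\begin{document}

\begin{abstract}
We construct convex cocompact closed surface subgroups of $\PU$ whose limit sets are wild knots and whose quotients are not plane bundles over surfaces. In each large genus we obtain infinitely many homeomorphism types of quotients. This happens for every integral value of the Toledo invariant which is not within a universal constant of the extreme values. It follows that complex hyperbolic quasi-Fuchsian space has infinitely many connected components with each such Toledo invariant. The main tool is a combination theorem for wedges about complex lines.
\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{sec:intro}

If a convex cocompact Kleinian group is isomorphic to the fundamental group of a closed orientable surface $S$, then its quotient is $S\times\R$ \cite{Marden}. In real hyperbolic $4$-space the group no longer determines the manifold. Non-trivial plane bundles over $S$ occur, and knotted necklaces of round spheres give surface groups whose limit sets are wild knots \cite{GLT, Kap-higher, Kuiper}. Those constructions use totally geodesic hypersurfaces, and the complex hyperbolic plane $\hyp$ has none.

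Let $S_g$ be the closed oriented surface of genus $g\geq2$. We call a representation $\rho:\pi_1(S_g)\to\PU$ {\it quasi-Fuchsian} if it is injective and its image $\Delta$ is discrete and convex cocompact. The limit set $\Lambda$ is then a Jordan curve in $S^3=\partial\hyp$. With $\Omega=S^3\setminus\Lambda$, the manifold $M=\hyp/\Delta$ is the interior of a compact manifold with boundary $Y=\Omega/\Delta$. The Toledo invariant $\tau(\rho)$ lies in $\frac23\Z$, so its integral values are even. It satisfies $|\tau|\leq 2g-2$ and labels the components of the representation variety \cite{Toledo, Xia}.

To our knowledge, $M$ is a plane bundle over $S_g$ in every example whose topology has been determined. Whether a discrete closed surface subgroup of $\PU$ can have any other quotient has been an open question; see \cite{Kap-lectures, PP-survey} for surveys of the subject and its problems. In this paper we show that it can, and that even the genus and the Toledo invariant together leave infinitely many possibilities.

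\medskip\noindent\textbf{Theorem A.} [Theorem \ref{thm:main}]
\textit{There is a constant $c>0$ with the following property. For every $g$ and every even integer $\tau$ with $|\tau|\leq 2g-2-c$, there are infinitely many quasi-Fuchsian representations of $\pi_1(S_g)$ with Toledo invariant $\tau$ such that
\begin{enumerate}
\item each limit set is a wild knot, which is locally flat at none of its points;
\item none of the quotients $M$ is homeomorphic to an $\R^2$-bundle over a surface;
\item the quotients $M$ are pairwise non-homeomorphic, and so are their ideal boundaries $Y$.
\end{enumerate}}

\medskip\noindent\textbf{Remark.}
Some restriction on $\tau$ is necessary. When $|\tau|=2g-2$ the representation preserves a complex line \cite{Toledo}, and $M$ is a plane bundle. We do not compute $c$, and we do not treat non-integral $\tau$.

\medskip\noindent\textbf{Corollary B.} [Corollary \ref{cor:components}]
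\textit{For $g$ and $\tau$ as in Theorem A, the space of quasi-Fuchsian representations of $\pi_1(S_g)$ with Toledo invariant $\tau$ has infinitely many connected components, even modulo automorphisms of $\pi_1(S_g)$.}
\medskip

The groups come from a combination theorem. A {\it wedge} about a complex line is a region which is exchanged with the opposite region by the half-turn about the line. A {\it necklace} is a bi-infinite string of wedges in which consecutive lines are orthogonal and non-consecutive wedges are disjoint. The precise definitions are in Section \ref{sec:wedges}.

\medskip\noindent\textbf{Theorem C.} [Theorem \ref{thm:comb}]
\textit{Let $G<\PU$ be torsion-free and convex cocompact. Suppose $G$ preserves a family of at least two disjoint necklaces, whose wedges miss the limit set of $G$ and fall into finitely many orbits. Then $G$ and the half-turns about the lines of the necklaces generate a convex cocompact group. It is the semidirect product of a right-angled Coxeter group with $G$.}

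\subsection{Some history}
Goldman, Kapovich and Leeb \cite{GKL} realized all even values of $\tau$ by gluing $\R$-Fuchsian and $\C$-Fuchsian pieces along closed geodesics. Further examples are in \cite{AGG, BG, Bronstein, PP-open}. All of these are plane bundles. The closest earlier result to Theorem A is due to Dutenhefner and Gusevskii \cite{DG}, who found a discrete subgroup of $\PU$ whose limit set is a wild knot. It is built on a string of tangent spheres, contains parabolic elements, and is not a closed surface group.

Our starting point is the tubular neighborhood theorem of Basmajian and Kim \cite{BK}. They spread a sector of normal directions over a complex line, using translations without holonomy. An isometry whose holonomy is large compared with the sector moves the resulting wedge off itself, even if it hardly moves the line. They also prove a combination theorem in which disjointness is tested on the shadows cast on a complex line. We use both ideas, though none of their theorems.

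Our wedges turn out to be bounded by the hypersurfaces introduced by Will \cite{Will} and called packs by Parker and Platis \cite{PP-open}. The ping-pong in Section \ref{sec:comb} is Tits's argument for Coxeter groups. Section \ref{sec:short} is a complex hyperbolic version of J\o rgensen's cyclic groups converging to a rank two parabolic group \cite{Jorgensen}; see \cite{Schwartz} for Dehn filling in spherical CR geometry.

\subsection{Outline of the proof}
The half-turn about a complex line fixes the line and has holonomy $\pi$, so we use wedges of angle $\pi$. If the sector is spread out from a point, as in \cite{BK}, the wedge is bounded by a bisector. We spread it out from a real geodesic instead. The wedge is then invariant under the half-turns about all the orthogonal complex lines through that geodesic. This lets each wedge of a necklace respect both of its neighbors.

Any Legendrian curve can be followed by a necklace of small wedges. We place necklaces along a two-component link in $T^2\times(-1,1)$, which we view as part of the ideal boundary of a rank two cusp. We then approximate the cusp group by cyclic groups $\langle A_n\rangle$, where $A_n$ is loxodromic with holonomy $2\pi/n$ and very short translation length. The necklaces persist, and the number of wedges in a period does not change. Their half-turns, together with $A_n$, generate a closed $2$-orbifold group whose isomorphism type is independent of $n$. To vary the Toledo invariant we attach a $\C$-Fuchsian group along $A_n$. This is possible because the shadow of the whole construction lies in the collar about the axis of $A_n$.

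Finally, the ideal boundary contains an incompressible Dehn filling of a fixed hyperbolic link exterior, with slope $(n,-1)$. Hyperbolic volume distinguishes infinitely many of these fillings.

\subsection{Plan of the paper and notation}
Sections \ref{sec:prelim} and \ref{sec:wedges} set up wedges and necklaces, and Section \ref{sec:comb} proves Theorem C. Section \ref{sec:short} describes the elements $A_n$. The necklaces are built in Section \ref{sec:legendrian} and the surface groups in Section \ref{sec:groups}. Theorem A and Corollary B are proved in Section \ref{sec:topology}. Table \ref{tab} lists the recurring notation.

\begin{table}[ht]
\begin{tabular}{|l|c|c|}
\hline
{\bf Object} & {\bf Notation} & {\bf Location}\\ \hline
Heisenberg translation, dilation & $T(\zeta,v)$, $D(\lambda)$ & Section \ref{sec:prelim}\\ \hline
sign function, wedge, bead & $s_P$, $W(P)$, $b(P)$ & Definition \ref{def:wedge}\\ \hline
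short loxodromic & $A_n$ & Section \ref{sec:short}\\ \hline
ideal boundary of $\hyp/\langle A_n\rangle$ & $H_n$ & Section \ref{sec:short}\\ \hline
filling solid tori & $V_3,V_4$ & Lemma \ref{lem:hopf}\\ \hline
tubes about the link & $V_1,V_2$ & Section \ref{sec:legendrian}\\ \hline
\end{tabular}
\medskip
\caption{Notation}\label{tab}
\end{table}

\section{Preliminaries}\label{sec:prelim}

Our reference is \cite{Goldman}. We view $\hyp$ as the unit ball in $\C^2$, with complex lines of curvature $-1$, and write $\cl$ for the closed ball.

Let $L$ be a complex line. In coordinates where $L=\{z_1=0\}$, the orthogonal projection to $L$ is $\Pi_L(z)=(0,z_2)$. It maps $\cl\setminus\partial L$ to $L$ and commutes with ${\rm Stab}(L)$. The image of a set is its {\it shadow}. The group ${\rm Stab}(L)\cong{\rm U}(1,1)$ is a central extension of ${\rm Isom}^+(L)$ by the circle of rotations about $L$. The {\it half-turn} about $L$ is $(z_1,z_2)\mapsto(-z_1,z_2)$.

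A {\it real plane} is an image of $\hyp\cap\R^2$ under $\PU$. The stabilizer of $\hyp\cap\R^2$ is ${\rm PO}(2,1)$. A {\it real half-plane} $P$ is a closed half of a real plane, bounded by a geodesic $\alpha(P)$. We write $L(P)$ for the complex line containing $\alpha(P)$. The real half-planes bounded by a given geodesic correspond to the unit vectors normal to its complex line at any one of its points. The group $\PU$ is transitive on real half-planes, and we give them the topology of a homogeneous space.

A discrete group $\Gamma$ is {\it convex cocompact} if $(\cl\setminus\Lambda(\Gamma))/\Gamma$ is compact. Equivalently, $\Gamma$ is finitely generated and its orbit map is a quasi-isometric embedding. In that case $\Lambda(\Gamma)$ is homeomorphic to the Gromov boundary of $\Gamma$; see \cite{Bowditch, Kap-lectures}. The Toledo invariant of $\rho$ is $\frac1{2\pi}\int_{S_g}f^*\omega$, where $f$ is a $\rho$-equivariant map to $\hyp$ and $\omega$ is the K\"ahler form.

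\subsection{Heisenberg coordinates}\label{sec:heis}
For computations at infinity we use the Hermitian form $\langle\zz,\mathbf w\rangle=z_1\bar w_3+z_2\bar w_2+z_3\bar w_1$. The null vectors $(-\frac12|\zeta|^2+iv,\zeta,1)$ identify $S^3\setminus\{\infty\}$ with the Heisenberg group $\mathcal N=\C\times\R$, in which
$$(\zeta,v)(\zeta',v')=(\zeta+\zeta',\,v+v'-\im(\bar\zeta\zeta')).$$
The left translations $T(\zeta,v)$ and the maps $D(\lambda):(\zeta,v)\mapsto(\lambda\zeta,|\lambda|^2v)$, $\lambda\in\C^*$, belong to $\PU$. The Cygan metric $d$ is the left-invariant metric with $d(0,(\zeta,v))=\big||\zeta|^2-2iv\big|^{1/2}$. It is multiplied by $|\lambda|$ under $D(\lambda)$. A curve is {\it Legendrian} if it is tangent to the kernel of the left-invariant contact form $dv+\im(\bar\zeta\,d\zeta)$.

\section{Wedges and necklaces}\label{sec:wedges}

\subsection{Wedges}
All square roots in this subsection are principal square roots of numbers with non-negative real part.

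\begin{defn}\label{def:wedge}
Let $P$ be a real half-plane. Choose ball coordinates in which $P=\{z\in\hyp\cap\R^2: z_1\geq0\}$, and for $z\in\cl$ set
\begin{equation}\label{eq:sign}
s_P(z)={\rm sign}\,\re\Big(z_1\,\overline{\sqrt{1-z_2^2}}\Big)\in\{-1,0,1\}.
\end{equation}
The {\it wedge} of $P$ is $W(P)=\{s_P\geq0\}$, and its {\it bead} is $b(P)=W(P)\cap S^3$.
\end{defn}

The sets $\{s_P\geq0\}$ and $\{s_P\leq0\}$ are compact, and both contain the closure of $L(P)$. The wedge meets each fiber of $\Pi_{L(P)}$ in a sector of angle $\pi$. These sectors are obtained from the one over the origin by translating without holonomy, first perpendicularly to $\alpha(P)$ and then along it.

\begin{lem}\label{lem:real}
The function $s_P$ does not depend on the choice of coordinates. If $Q$ is the real plane containing $P$, then $W(P)\cap\overline Q=\overline P$. Half-planes of $Q$ with disjoint closures in $\cl$ have disjoint wedges.
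\end{lem}

\begin{proof}
It is enough to find a map $p:\cl\to\overline Q$, depending only on $Q$ and equal to the identity on $\overline Q$, such that $s_P(z)$ is the sign of the first coordinate of $p(z)$. Indeed, we then have $W(P)=p^{-1}(\overline P)$.

Put $q=\sqrt{1-z_1^2-z_2^2}$ and $w=\sqrt{1-z_2^2}$. We have $q=0$ exactly on the ideal boundary of $Q$. There we set $p(z)=z$, and $s_P(z)={\rm sign}\,z_1$ as required.

Elsewhere let $\uu=(z_1,z_2,1)/q$. Up to sign, this is the only lift of $z$ with $u_1^2+u_2^2-u_3^2=-1$. Since $|u_1|^2+|u_2|^2-|u_3|^2\leq0$,
$$(\re u_1)^2+(\re u_2)^2-(\re u_3)^2\leq-\tfrac12.$$
So $\re\uu$ represents a point $p(z)\in Q$. The map $p$ commutes with ${\rm PO}(2,1)$, and hence depends only on $Q$. As $\re q>0$, the first coordinate of $p(z)$ has the sign of $\re(z_1\bar q)$.

It remains to compare this with the sign of $\re(z_1\bar w)$ when $z_1\neq0$. We have
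$$\frac{w^2}{z_1^2}=\frac{q^2}{z_1^2}+1,\qquad |w|^2\geq1-|z_2|^2\geq|z_1|^2.$$
Therefore $q^2/z_1^2$ is a negative real number if and only if $w^2/z_1^2$ is. That is, $\re(z_1\bar q)$ and $\re(z_1\bar w)$ vanish together. Now let $q_t$ be the value of $q$ at $(tz_1,z_2)$, for $0\leq t\leq1$. If $\re(z_1\bar w)\neq0$, then $\re(z_1\bar q_t)$ never vanishes, and $q_0=w$. So the signs agree.
\end{proof}

In particular $W(gP)=gW(P)$ for $g\in\PU$. Hence $W(P)$ and $b(P)$ vary continuously with $P$ in the Hausdorff topology.

\begin{lem}\label{lem:sym}
Let $R$ be the half-turn about $L(P)$. Let $R'$ be the half-turn about a complex line which meets $L(P)$ orthogonally at a point of $\alpha(P)$. Then
$$RR'=R'R,\qquad s_P\circ R=-s_P,\qquad s_P\circ R'=s_P.$$
\end{lem}

\begin{proof}
Choose the coordinates in Definition \ref{def:wedge} with the intersection point at the origin. Then $R(z)=(-z_1,z_2)$ and $R'(z)=(z_1,-z_2)$.
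\end{proof}

\begin{lem}\label{lem:beads}
If $b(P)\cap b(P')=\emptyset$, then $W(P)\cap W(P')=\emptyset$.
\end{lem}

\begin{proof}
On $\hyp$ the function $s_P$ is the sign of $\re f$, where $f=z_1/\sqrt{1-z_2^2}$ is a holomorphic submersion. Let $f'$ be the corresponding function for $P'$. By hypothesis $W(P)\cap W(P')$ is a compact subset of $\hyp$. Suppose it contains a point $x$, and let $C$ be the component of $\{f=f(x)\}$ through $x$. This is a non-compact complex curve, closed in $\hyp$ and contained in $W(P)$. The subset of $C$ where $\re f'\geq0$ is non-empty and compact. By the maximum principle $\re f'$ is constant on $C$. So this subset is all of $C$, a contradiction.
\end{proof}

\subsection{Necklaces}

\begin{defn}
A sequence $(P_j)_{j\in\Z}$ of real half-planes is {\it right-angled} if, for each $j$, the lines $L(P_j)$ and $L(P_{j+1})$ meet orthogonally at a point of $\alpha(P_j)\cap\alpha(P_{j+1})$. It is a {\it necklace} if moreover $W(P_j)\cap W(P_{j'})=\emptyset$ whenever $|j-j'|\geq2$. It is {\it $A$-periodic of period $2k$} if $AP_j=P_{j+2k}$ for all $j$.
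\end{defn}

\begin{exa}\label{ex:standard}
The circle $\{(x,0):x\in\R\}\cup\{\infty\}$ bounds a real plane, which we identify, up to scale, with the upper half-plane. Let $P^0_j$ be the half-plane in it whose ideal boundary is $[j-\frac1{\sqrt2},j+\frac1{\sqrt2}]$. Consecutive boundary geodesics are perpendicular. They lie in a real plane, so their complex lines are orthogonal. Non-consecutive intervals are disjoint. By Lemma \ref{lem:real}, $(P_j^0)$ is a necklace and its beads are compact subsets of $\mathcal N$. Note that $P^0_j=T(j,0)P^0_0$.
\end{exa}

The next lemma corrects a sequence which is only approximately right-angled.

\begin{lem}[Straightening]\label{lem:straight}
There is a rule which assigns to a sequence $(Q_j)$ of real half-planes new half-planes $Q_j^*$, possibly undefined, with the following properties.
\begin{enumerate}
\item $Q_j^*$ is a continuous $\PU$-equivariant function of $(Q_{j-2},\dots,Q_{j+2})$, defined on an open set. This function depends only on the parity of $j$.
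\item If $Q_{j-2},\dots,Q_{j+2}$ are consecutive terms of a necklace, then $Q_j^*=Q_j$.
\item If all the $Q_j^*$ are defined, they form a right-angled sequence.
\end{enumerate}
\end{lem}

\begin{proof}
For even $j$ let $L_j=L(Q_j)$. For odd $j$, provided $L_{j-1}$ and $L_{j+1}$ have disjoint closures, let $L_j$ be the complex line containing their common perpendicular. Consecutive lines $L_j$ meet orthogonally. Provided the two points $L_j\cap L_{j\pm1}$ are distinct, let $\alpha_j$ be the geodesic through them and $m_j$ their midpoint.

Take the inward unit normal of $Q_j$ at the point of $\alpha(Q_j)$ nearest to $m_j$. Parallel transport it along the geodesic to $m_j$, and take its component normal to $L_j$. Provided this component is non-zero, it determines a real half-plane $Q_j^*$ bounded by $\alpha_j$.

The provisos are open conditions, and (1) and (3) are clear. In a necklace $L(Q_{j-1})$ and $L(Q_{j+1})$ have disjoint closures, and their common perpendicular lies on $\alpha(Q_j)$. This gives (2).
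\end{proof}

\section{A combination theorem for wedges}\label{sec:comb}

Let $G<\PU$ be torsion-free and convex cocompact. Let $I$ be the vertex set of a graph which is a disjoint union of at least two bi-infinite paths, and suppose $G$ acts on this graph with finitely many orbits. Let $(P_a)_{a\in I}$ be a $G$-equivariant family of real half-planes which is right-angled along each path. Write $s_a$, $W_a$ and $R_a$ for the sign function, the wedge and the half-turn of $P_a$. By Lemma \ref{lem:sym}, $r_a\mapsto R_a$ defines a representation of the right-angled Coxeter group
$$\Cox=\langle\, r_a,\ a\in I\mid r_a^2=1,\ r_ar_b=r_br_a\text{ for adjacent }a,b\,\rangle,$$
and hence of $\Cox\rtimes G$.

\begin{thm}\label{thm:comb}
Suppose that each $W_a$ misses $\Lambda(G)$, and that $W_a\cap W_b=\emptyset$ whenever $a$ and $b$ are distinct and not adjacent. Put
$$F^\circ=\cl\setminus\Big(\Lambda(G)\cup\bigcup_{a\in I}W_a\Big).$$
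Then $\Cox\rtimes G\to\PU$ is injective, and its image $\Gamma$ is discrete and convex cocompact. Moreover $F^\circ\cap\Lambda(\Gamma)=\emptyset$, and $\gamma F^\circ\cap F^\circ=\emptyset$ for $\gamma\in\Gamma\setminus G$.
\end{thm}

\begin{proof}
The group $G$ acts properly discontinuously on $\cl\setminus\Lambda(G)$, so the wedges are locally finite there and $F^\circ$ is open. The union of the wedges of one path and the union of all the other wedges are disjoint, non-empty and relatively closed. They cannot cover the connected set $\cl\setminus\Lambda(G)$. So we may fix $o\in F^\circ\cap\hyp$.

\smallskip\noindent{\it Step 1: ping-pong.}
Call $a$ a {\it descent} of $w\in\Cox$ if some reduced word for $w$ begins with $r_a$. We claim that for $x\in F^\circ$,
\begin{equation}\label{eq:pingpong}
s_a(wx)=1\ \text{ if $a$ is a descent of $w$},\qquad s_a(wx)=-1\ \text{ otherwise}.
\end{equation}
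We induct on the length of $w$, the case $w=1$ being clear. Recall that two reduced words for the same element differ by interchanges of commuting neighbors \cite[\S3.4]{Davis}. Write $w=r_bw'$ with $w'$ shorter.
\begin{itemize}
\item The index $b$ is not a descent of $w'$, so $s_b(wx)=-s_b(w'x)=1$.
\item If $a$ is adjacent to $b$, then $s_a(wx)=s_a(w'x)$ by Lemma \ref{lem:sym}. Also $a$ is a descent of $w$ if and only if it is a descent of $w'$.
\item Any other $a$ is not a descent of $w$, and $s_a(wx)=-1$ because $wx\in W_b$.
\end{itemize}
This proves \eqref{eq:pingpong}, and so $wF^\circ\cap F^\circ=\emptyset$ for $w\neq1$. The set $F^\circ$ is $G$-invariant, and $G$ acts freely and properly discontinuously on $\hyp$. Hence every non-trivial element of $\Cox\rtimes G$ moves a small ball about $o$ off itself, and the representation is injective with discrete image.

\smallskip\noindent{\it Step 2: local tiling.}
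Let
$$F=\{x\in\cl\setminus\Lambda(G): s_a(x)\leq0\text{ for all }a\}.$$
By \eqref{eq:pingpong}, $\Gamma o\cap F=Go$. Fix $x\in F$ and let $K=\{a:s_a(x)=0\}$. The set $K$ is empty, a single vertex, or an adjacent pair, so it generates a finite subgroup $\Cox_K$. Consider the open sets
$$O=\cl\setminus\Big(\Lambda(G)\cup\bigcup_{b\notin K}W_b\Big),\qquad U=\bigcup_{}\nolimits\Big\{y\in\cl: \Cox_K\,y\subset O\Big\}=\bigcap_{u\in\Cox_K}uO.$$
Suppose $y\in O$ satisfies $s_a(y)=0$ for all $a\in K$. For $a\in K$, the point $R_ay$ has the same two properties. Indeed, $R_a$ preserves $s_b$ for $b$ adjacent to $a$, and $R_ay$ lies in $W_a$, which misses $\Lambda(G)$ and all non-adjacent wedges. It follows that $x\in U$.

For $a\in K$, the half-turn $R_a$ reverses $s_a$ and preserves the other sign indexed by $K$, if there is one. So every point of $U$ has a $\Cox_K$-translate in $F$. Thus $U\subset\Cox_KF$, which shows that $\Gamma F$ is open. It also shows that $\Gamma o\cap U\subset\Cox_KGo$. The set $\Cox_KGo$ accumulates only on $\Cox_K\Lambda(G)$, which misses $U$. Hence $x\notin\Lambda(\Gamma)$.

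\smallskip\noindent{\it Step 3: compactness.}
The space $(\cl\setminus\Lambda(\Gamma))/\Gamma$ is connected and Hausdorff. By Step 2, $F$ maps onto an open subset of it. This subset is also compact, because $F/G$ is closed in the compact space $(\cl\setminus\Lambda(G))/G$. So it is the whole space, and $\Gamma$ is convex cocompact.
\end{proof}

\section{Short loxodromics, holonomy, and shadows}\label{sec:short}

We use the Hermitian form of Subsection \ref{sec:heis}. For $n\in\{2,3,\dots,\infty\}$ put $\kappa=\pi/n$ and $\epsilon=\sqrt{2\kappa}$, and define
$$B=\begin{pmatrix}0&-1&0\\-\kappa&0&1\\0&\kappa&0\end{pmatrix},\qquad
\Phi_n(p,q)=\exp\Big(\big(q+\tfrac pn\big)B-ipB^2\Big).$$
Both $B$ and $iB^2$ are skew-adjoint, so $\Phi_n:\R^2\to\PU$ is a homomorphism. With $(iy,0)\in\mathcal N$, set
$$A_n=\Phi_n(1,0),\qquad \Psi_n(p,q,y)=\Phi_n(p,q)\,(iy,0),\qquad Z_n=\Psi_n(\R^2\times[-1,1]).$$
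As $n\to\infty$ we have $\Phi_n\to\Phi_\infty$ and $\Psi_n\to\Psi_\infty$, smoothly on compact sets. One computes $\Phi_\infty(p,q)=T(q,p)$ and $\Psi_\infty(p,q,y)=(q+iy,\,p-qy)$. So $A_\infty=T(0,1)$, and $\Psi_\infty:\R^3\to\mathcal N$ is a diffeomorphism.

Now let $n$ be finite. The vectors $\ee_\pm=(-1,\pm\epsilon,\kappa)$ and $\nn=(1,0,\kappa)$ satisfy $B\ee_\pm=\pm\epsilon\,\ee_\pm$ and $B\nn=0$. The $\ee_\pm$ are null and orthogonal to $\nn$, while $\langle\ee_+,\ee_-\rangle=-4\kappa$ and $\langle\nn,\nn\rangle=2\kappa$. Thus $\Phi_n(p,q)$ fixes $\nn$ and multiplies $\ee_\pm$ by
\begin{equation}\label{eq:eigen}
\exp\Big(\pm\epsilon\big(q+\tfrac pn\big)-\tfrac{2\pi ip}{n}\Big).
\end{equation}
Let $\xi_\pm\in S^3$ be the points represented by $\ee_\pm$, and let $L_n$ be the complex line polar to $\nn$. The element $A_n$ is loxodromic with fixed points $\xi_\pm$. It has translation length $2\epsilon/n$ and holonomy $2\pi/n$ about $L_n$. We put
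$$H_n=(S^3\setminus\{\xi_\pm\})/\langle A_n\rangle\cong S^2\times S^1,\qquad T^2=\R^2/\Z^2.$$

\begin{lem}\label{lem:hopf}
For finite $n$ the following hold.
\begin{enumerate}
\item $Z_n$ misses $\partial L_n$. Its shadow on $L_n$ lies within distance $O(n^{-1/2})$ of the axis of $A_n$.
\item Two points of $\R^2\times[-1,1]$ have the same image under $\Psi_n$ if and only if they differ by an element of $\Z(n,-1,0)$.
\item $\Psi_n$ induces a smooth embedding $T^2\times[-1,1]\to H_n$. The closure of its complement consists of two solid tori $V_3,V_4$. Their meridians have slope $(n,-1)$, and their cores make up $(\partial L_n\setminus\{\xi_\pm\})/\langle A_n\rangle$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z\in S^3\setminus\partial L_n$ have the lift $\zz=x_+\ee_++x_-\ee_-+x_0\nn$. As $\zz$ is null, $|x_0|^2=4\re(x_+\bar x_-)$. The coordinate $x_+/x_-$ identifies $L_n$ with the right half-plane and the axis of $A_n$ with the positive reals. So the signed distance $t(z)$ from the axis to the shadow of $z$ satisfies
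$$\sinh t(z)=\frac{\im(x_+\bar x_-)}{\re(x_+\bar x_-)}=\epsilon\,\frac{\im\langle\zz,B\zz\rangle}{|\langle\zz,\nn\rangle|^2}.$$
The point $(iy,0)$ has the lift $\zz=(-y^2/2,iy,1)$. For $|y|\leq1$ we have $\langle\zz,\nn\rangle=1-\kappa y^2/2>0$, so this point is not on $\partial L_n$, and
\begin{equation}\label{eq:shadow}
\sinh t(iy,0)=\frac{\epsilon\,y\,(2+\kappa y^2)}{(1-\kappa y^2/2)^2}.
\end{equation}
Since $t$ is invariant under $\Phi_n(\R^2)$, this proves (1).

By \eqref{eq:eigen} the kernel of $\Phi_n$ is $\Z(n,-1)$. In Heisenberg coordinates with $\{\xi_\pm\}=\{0,\infty\}$, its image is the group of all $D(\lambda)$. This group acts freely off the vertical axis, with orbits $\{v=r|\zeta|^2,\ \zeta\neq0\}$, $r\in\R$. The right side of \eqref{eq:shadow} has positive derivative on $[-1,1]$. So the arc $y\mapsto(iy,0)$ is transverse to the orbits and meets each at most once. This proves (2), and shows that $\Psi_n$ is a local diffeomorphism. As $\Z(1,0)+\Z(n,-1)=\Z^2$, it induces the embedding in (3).

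In the same coordinates $Z_n=\{r_1|\zeta|^2\leq v\leq r_2|\zeta|^2,\ \zeta\neq0\}$ for some $r_1<r_2$. Each of the two complementary regions is swept out by the real dilates of a round cap of the unit Cygan sphere. Its quotient by $\langle A_n\rangle$ is a solid torus, with the cap as a meridian disc and the image of a vertical half-axis as core. The boundary of the cap is an orbit of the rotation group $\Phi_n(\R(n,-1))$, and so has slope $(n,-1)$.
\end{proof}

\begin{lem}\label{lem:fuchsian}
For all large $n$ and all $h\geq2$ there is a convex cocompact group $G<{\rm Stab}(L_n)$, acting freely on $L_n$, such that
\begin{enumerate}
\item $\Sigma=L_n/G$ is a closed surface of genus $h$;
\item $A_n\in G$ represents a non-separating simple closed geodesic of $\Sigma$;
\item $\gamma Z_n\cap Z_n=\emptyset$ for all $\gamma\in G\setminus\langle A_n\rangle$.
\end{enumerate}
\end{lem}

\begin{proof}
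Take a hyperbolic surface of genus $h$ with a non-separating simple closed geodesic of length $2\epsilon/n$. Let its group act on $L_n$ so that this geodesic corresponds to $A_n|_{L_n}$. A Fuchsian surface group lifts to ${\rm SU}(1,1)<{\rm Stab}(L_n)$. The geodesic is primitive in homology, so we can multiply the lift by a character, with values in the rotations about $L_n$, in such a way that the geodesic is sent to $A_n$. This gives (1) and (2).

By the collar lemma \cite{Buser}, the geodesic has an embedded collar of width ${\rm arcsinh}(1/\sinh(\epsilon/n))$, and this tends to infinity. By Lemma \ref{lem:hopf}(1), the shadow of $Z_n$ lies in the lift of the collar when $n$ is large. So an element of $G\setminus\langle A_n\rangle$ moves the shadow off itself. It commutes with $\Pi_{L_n}$, and (3) follows.
\end{proof}

\section{Necklaces along Legendrian links}\label{sec:legendrian}

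\begin{lem}\label{lem:legendrian}
Let $\sigma=(\zeta,v):\R\to\mathcal N$ be a smooth injective Legendrian curve with $|\zeta'|=1$ and $\sigma(t+\ell)=A_\infty\sigma(t)$, where $\ell>0$. Let $U$ be an $A_\infty$-invariant open neighborhood of its image. For every large $k$ there is an $A_\infty$-periodic necklace of period $2k$ whose beads lie in $U$.
\end{lem}

\begin{proof}
Put $\delta=\ell/2k$ and
$$g_j=T(\sigma(j\delta))\,D(\delta\zeta'(j\delta)),\qquad Q_j=g_jP_0^0,$$
where $P^0_0$ is as in Example \ref{ex:standard}. Then $Q_{j+2k}=A_\infty Q_j$.

The curve $r\mapsto\sigma(t)^{-1}\sigma(t+r)=(\eta(r),u(r))$ is Legendrian, with $\eta=r\zeta'(t)+O(r^2)$ and $\eta'=\zeta'(t)+O(r)$. Hence $u'=-\im(\bar\eta\eta')=O(r^2)$ and $u=O(r^3)$, uniformly in $t$. It follows that
$$g_j^{-1}g_{j+1}=T\big(1+O(\delta),O(\delta)\big)\,D\big(1+O(\delta)\big).$$
So for each fixed $m$ we have $g_j^{-1}Q_{j+m}\to P^0_m$ as $k\to\infty$, uniformly in $j$. By Lemma \ref{lem:straight}, for large $k$ the half-planes $P_j=Q_j^*$ are all defined and form an $A_\infty$-periodic right-angled sequence. Moreover
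\begin{equation}\label{eq:model}
g_j^{-1}P_{j+m}\to P^0_m\quad\text{uniformly in }j.
\end{equation}

Choose $R$ so that $b(P_0^0)$ lies in the open Cygan ball of radius $R$ about $0$. For large $k$, \eqref{eq:model} places $b(P_j)$ in the open ball of radius $R\delta$ about $\sigma(j\delta)$, and so in $U$. There is a constant $\theta>0$ with
$$d(\sigma(t),\sigma(t'))\geq\min\{|t-t'|/2,\ \theta\}.$$
For nearby parameters this holds because the left side is at least $|\zeta(t)-\zeta(t')|$. For the others it follows from injectivity and periodicity. Therefore, once $2R\delta<\theta$, the beads $b(P_j)$ and $b(P_{j+m})$ are disjoint for $|m|\geq4R$. For the finitely many $m$ with $2\leq|m|<4R$, they are disjoint for large $k$ by \eqref{eq:model}. Lemma \ref{lem:beads} completes the proof.
\end{proof}

Call a smooth link $J=J_1\cup J_2$ in $T^2\times(-1,1)$ {\it admissible} if both components are homotopic to the curve of slope $(1,0)$. The contact structure of $\mathcal N$ pulls back under $\Psi_\infty$ and descends to $T^2\times(-1,1)$. After an isotopy we may assume that $J$ is Legendrian \cite[\S3.3]{Geiges}. Fix disjoint closed tubular neighborhoods $V_1,V_2\subset T^2\times(-1,1)$ of $J_1,J_2$.

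Using Lemma \ref{lem:hopf}, we regard $V_1,V_2,V_3,V_4$ as disjoint solid tori in $H_n$. The core of each generates $\pi_1(H_n)$. For a subset of $H_n$, a tilde denotes its preimage in $S^3\setminus\{\xi_\pm\}$. The point of the next proposition is that the period does not grow with $n$.

\begin{prop}\label{prop:necklace}
There is an integer $k_0=k_0(J)$ with the following property. If $i\in\{1,2\}$ and $k\geq k_0$, then for all large $n$ there is an $A_n$-periodic necklace of period $2k$ whose beads lie in $\inte\wt V_i$.
\end{prop}

\begin{proof}
Let $\widehat V$ be a component of the preimage of $V_i$ in $\R^2\times(-1,1)$. Its stabilizer in $\Z^2$ is $\Z(1,0)$, which meets $\Z(n,-1)$ trivially. By Lemma \ref{lem:hopf}(2), $\Psi_n$ maps $\widehat V$ injectively into $\wt V_i$.

For $k$ large, Lemma \ref{lem:legendrian} gives an $A_\infty$-periodic necklace $(P_j)$ of period $2k$ with beads in $\Psi_\infty(\inte\widehat V)$. This determines $k_0$. Let $O_j$ be the open Euclidean neighborhood of $\Psi_\infty^{-1}(b(P_j))$ of a fixed small radius. Then $O_{j+2k}=O_j+(1,0,0)$. By periodicity we can choose the radius so that $O_j\subset\inte\widehat V$, and $O_j\cap O_{j'}=\emptyset$ for $|j-j'|\geq2$.

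Define $Q^n_{j+2km}=A_n^mP_j$ for $0\leq j<2k$ and $m\in\Z$. For each $j$ we have $Q_j^n\to P_j$ as $n\to\infty$. Apply Lemma \ref{lem:straight}; by equivariance, only one period has to be checked. For large $n$ we obtain an $A_n$-periodic right-angled sequence $P_j^n=(Q_j^n)^*$, with $P^n_j\to P_j$ for each $j$.

The maps $\Psi_n$ converge smoothly to the diffeomorphism $\Psi_\infty$. So any compact subset of $\Psi_\infty(O_j)$ lies in $\Psi_n(O_j)$ for large $n$. Hence, for large $n$,
$$b(P_j^n)\subset\Psi_n(O_j)$$
for $0\leq j<2k$, and then for all $j$ by periodicity. Since $\Psi_n$ is injective on $\widehat V$, non-consecutive beads are disjoint. By Lemma \ref{lem:beads}, $(P_j^n)$ is a necklace.
\end{proof}

\section{The surface groups}\label{sec:groups}

Let $J$ be an admissible link, and put $E=H_n\setminus\inte(V_1\cup\dots\cup V_4)$.

\begin{prop}\label{prop:groups}
Let $k_1,k_2\geq k_0(J)$ and $h\geq1$. For all large $n$ there is a quasi-Fuchsian representation of genus $h+k_1+k_2$ and Toledo invariant $2h-2$, whose image $\Delta$ has the following properties.
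\begin{enumerate}
\item $A_n$ is a primitive element of $\Delta$.
\item $\wt E$ misses $\Lambda(\Delta)$, and $\gamma\wt E\cap\wt E=\emptyset$ for $\gamma\in\Delta\setminus\langle A_n\rangle$.
\item If $h=1$, then $\Lambda(\Delta)$ meets both $\wt V_1$ and $\wt V_2$. If $h\geq2$, then $\Lambda(\Delta)$ meets both $\wt V_1\cup\wt V_2$ and $\wt V_3\cup\wt V_4$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $A=A_n$. Take necklaces of periods $2k_1$ and $2k_2$ from Proposition \ref{prop:necklace}, and index them by $I_0=\{1,2\}\times\Z$. Their beads lie in the disjoint sets $\inte\wt V_1$ and $\inte\wt V_2$, which miss $\xi_\pm$. In view of Lemma \ref{lem:beads}, Theorem \ref{thm:comb} applies with $G=\langle A\rangle$. It gives a convex cocompact group $\Gamma_0=\Cox_0\rtimes\langle A\rangle$ with
\begin{equation}\label{eq:limit}
\Lambda(\Gamma_0)\subset\wt V_1\cup\wt V_2\cup\{\xi_\pm\}.
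\end{equation}

The group $\Gamma_0$ has generators $A$ and $r_{i,j}$, and relations
$$r_{i,j}^2=(r_{i,j}r_{i,j+1})^2=1,\qquad Ar_{i,j}A^{-1}=r_{i,j+2k_i}.$$
This is the fundamental group of a closed $2$-orbifold $\mathcal O$, namely an annulus whose boundary circles are mirrored and carry $2k_1$ and $2k_2$ right-angled corners. The element $A$ is the core curve. As $\chi(\mathcal O)=-(k_1+k_2)/2$, the orbifold is hyperbolic.

Map $\Gamma_0$ onto $(\Z/2)^2$ by sending $A$ to $0$, and $r_{i,j}$ to the first or second basis vector according to the parity of $j$. This map is injective on the local groups of $\mathcal O$, and the orientation character factors through it. So its kernel $\Delta_0$ is the fundamental group of a closed orientable surface $S$, made of four copies of the annulus and of genus $1+k_1+k_2$. The element $A$ represents the core of one of these copies. That simple closed curve is non-separating, because $A$ survives under $\Delta_0\to\Gamma_0/\Cox_0\cong\Z$.

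Conjugation by $r_{1,0}$ induces an orientation-reversing automorphism of $\Delta_0$. It is also a conjugation in $\PU$, and these preserve the Toledo invariant. Hence $\Delta_0$ has Toledo invariant $0$.

\smallskip\noindent{\it Case $h=1$.}
Take $\Delta=\Delta_0$. Property (1) holds because $A$ represents a simple closed curve. Property (2) follows from Theorem \ref{thm:comb}, since $\wt E\subset F^\circ$. For each $a\in I_0$ we have $s_a(\xi_+)=-1$. So the point $R_a\xi_+$ of $\Lambda(\Gamma_0)=\Lambda(\Delta)$ lies in $b(P_a)$, which gives (3).

\smallskip\noindent{\it Case $h\geq2$.}
Take $G$ and $\Sigma$ from Lemma \ref{lem:fuchsian}, and use all the $G$-translates of the two necklaces. There is one pair for each coset $\gamma\langle A\rangle$, and its beads lie in $\gamma Z_n$. These sets are pairwise disjoint and miss $\Lambda(G)=\partial L_n$. So Lemma \ref{lem:beads} and Theorem \ref{thm:comb} give a convex cocompact group
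$$\Gamma=\Cox\rtimes G\cong G*_{\langle A\rangle}\Gamma_0,$$
where the isomorphism is read from the presentations. We have $\wt E\subset F^\circ\cap Z_n$. By Theorem \ref{thm:comb} and Lemma \ref{lem:fuchsian}(3), property (2) holds for $\Gamma$, and so for every subgroup containing $A$.

Give $\Sigma$ and $\mathcal O$ hyperbolic metrics in which the geodesics representing $A$ have the same length. Then $\Gamma$ acts properly and cocompactly on a ${\rm CAT}(-1)$ space $\mathcal T$, made of hyperbolic planes glued along the axes of the conjugates of $A$ in the pattern of the Bass--Serre tree \cite[Chapter II.11]{BH}. Four half-planes meet along each such axis, and the union of any two of them is convex.

Orient $\Sigma$ as a complex curve and $S$ arbitrarily. Cut both surfaces along the geodesic of $A$. Glue the left side of each cut to the right side of the other. The result is a connected closed oriented hyperbolic surface $S'$ with $\chi(S')=\chi(\Sigma)+\chi(S)$, so its genus is $h+k_1+k_2$.

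The natural map $S'\to\Sigma\cup_AS$ induces a map from the universal cover of $S'$ to $\mathcal T$ which is locally an isometric embedding. It is therefore an isometric embedding \cite[Proposition II.4.14]{BH}. Thus $\pi_1(S')$ maps isomorphically onto an undistorted subgroup $\Delta<\Gamma$, and $\Delta$ is convex cocompact. The fundamental class of $S'$ maps to $[\Sigma]+[S]$, so the Toledo invariant is $(2h-2)+0$.

Place the base point on one of the two gluing curves. Then $A$ represents that simple closed curve, which gives (1). The group $\Delta$ contains the fundamental groups of the two cut surfaces, and these are non-elementary subgroups of $G$ and of $\Delta_0$. The first has limit points in $\partial L_n\setminus\{\xi_\pm\}\subset\wt V_3\cup\wt V_4$. The second has limit points in $\wt V_1\cup\wt V_2$, by \eqref{eq:limit}. This is (3).
\end{proof}

\section{The ideal boundary and the proof of Theorem A}\label{sec:topology}

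\subsection{An incompressible link exterior}
Let $\Delta$ be given by Proposition \ref{prop:groups}. Write $\Lambda$ for its limit set, $\Omega=S^3\setminus\Lambda$, and $Y=\Omega/\Delta$.

The Jordan curve $\Lambda$ passes through $\xi_\pm$ and misses $\wt E$. Each of the two arcs of $\Lambda\setminus\{\xi_\pm\}$ therefore lies in the interior of a single $\wt V_i$. By property (3) they lie in different ones, say $\wt V_a$ and $\wt V_b$. Here $\{a,b\}=\{1,2\}$ if $h=1$, while $a\in\{1,2\}$ and $b\in\{3,4\}$ if $h\geq2$. Put
$$E'=H_n\setminus\inte(V_a\cup V_b),$$
so that $\wt E\subset\wt E'\subset\Omega$.

\begin{lem}\label{lem:incompressible}
The natural map $E'\to Y$ is an embedding. Both $E'$ and its boundary tori are $\pi_1$-injective in $Y$.
\end{lem}

\begin{proof}
The sets $\wt E$ and $\wt E'$ are connected, since $\pi_1(E)$ surjects onto $\pi_1(H_n)$. The frontier of $\wt E'$ in $S^3$ lies in $\wt E\cup\{\xi_\pm\}$.

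Let $\gamma\in\Delta\setminus\langle A_n\rangle$. As $\Delta$ is discrete and torsion-free and $A_n$ is primitive, $\gamma\xi_+\notin\{\xi_\pm\}$. Hence $\gamma\xi_+\in\inte(\wt V_a\cup\wt V_b)$. The connected set $\gamma\wt E$ accumulates at this point and misses the frontier of $\wt E'$. Therefore $\gamma\wt E\cap\wt E'=\emptyset$. Applying this to $\gamma^{-1}$ gives $\wt E\cap\gamma\wt E'=\emptyset$. So the connected set $\gamma\wt E'\subset\Omega$ also misses the frontier of $\wt E'$. It contains $\gamma\wt E$, and hence $\gamma\wt E'\cap\wt E'=\emptyset$. Thus $E'$ embeds in $Y$.

Let $\mu$ be a meridian of $V_a$. The homomorphism $\pi_1(Y)\to\Delta$ kills $\mu$ and sends a longitude of $V_a$ to $A_n^{\pm1}$. So the kernel of $\pi_1(\partial V_a)\to\pi_1(Y)$ lies in $\langle\mu\rangle$. It suffices to show that a lift $\tilde\mu$ has infinite order in $H_1(\Omega)$.

Identify each of $\wt V_a,\wt V_b$ with $D^2\times\R$, with $A_n$ acting as a translation of $\R$. The discs $D^2\times\{t\}$ shrink to $\xi_\pm$ as $t\to\pm\infty$, and in each tube the arc of $\Lambda$ runs from one end to the other. Contract the $D^2$ factors, and then make the $\R$-coordinates monotone. This homotopes $\Lambda$, in the complement of $\tilde\mu$, to the loop formed by the two cores and $\xi_\pm$. That loop crosses a meridian disc bounded by $\tilde\mu$ once, transversally. So $\tilde\mu$ has linking number $\pm1$ with $\Lambda$, and has infinite order in $H_1(\Omega)$.

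The same argument applies to $V_b$. Cutting $Y$ along the two $\pi_1$-injective tori expresses $\pi_1(Y)$ as a graph of groups with $\pi_1(E')$ as a vertex group. So $\pi_1(E')$ injects.
\end{proof}

\subsection{Infinitely many quotients}
We use the following results about $3$-manifolds. A compact $3$-manifold is called hyperbolic if its interior has a complete hyperbolic metric of finite volume.

\begin{enumerate}
\item[(a)] Every non-empty link in $T^2\times(-1,1)$ is homotopic to a link whose exterior in $T^2\times[-1,1]$ is hyperbolic. This is Myers's theorem \cite{Myers} together with Thurston's hyperbolization theorem \cite{Thurston-bull}.
\item[(b)] Fill a fixed non-empty set of cusps of a hyperbolic manifold $N$, along slopes which tend to infinity on each of them. The fillings are eventually hyperbolic. Their volumes are less than ${\rm vol}(N)$ and converge to it \cite[Chapters 5 and 6]{Thurston}.
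\item[(c)] In a closed orientable irreducible $3$-manifold, a hyperbolic submanifold bounded by incompressible tori is homeomorphic to one of the finitely many pieces of the torus decomposition. This follows from the uniqueness of that decomposition \cite[\S1.2]{Hatcher}.
\item[(d)] Closed orientable Haken manifolds with isomorphic fundamental groups are homeomorphic \cite{Waldhausen}.
\end{enumerate}

\begin{thm}\label{thm:main}
There is $c>0$ such that, whenever $\tau$ is an even integer and $|\tau|\leq2g-2-c$, there are infinitely many quasi-Fuchsian representations of $\pi_1(S_g)$ with Toledo invariant $\tau$ which satisfy (1), (2) and (3) of Theorem A.
\end{thm}

\begin{proof}
Using (a), fix two admissible links. The first has hyperbolic exterior. The second consists of a knot with hyperbolic exterior and a parallel copy of it. Let $k_0$ be the larger of their constants in Proposition \ref{prop:necklace}, and set $c=4k_0$.

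An orientation-reversing automorphism of $\pi_1(S_g)$ changes the sign of the Toledo invariant, so we may assume $\tau\geq0$. Put $h=1+\tau/2$. Then $g-h\geq2k_0$, and we can write $g=h+k_1+k_2$ with $k_1,k_2\geq k_0$. Apply Proposition \ref{prop:groups}, with the first link if $h=1$ and with the second if $h\geq2$. For all large $n$ we obtain a quasi-Fuchsian group $\Delta_n$ of genus $g$ and Toledo invariant $\tau$. Denote the associated objects by $\Lambda_n$, $\Omega_n$, $M_n$, $Y_n$ and $E_n'$.

By Lemma \ref{lem:hopf}(3), $E_n'$ is a Dehn filling of slope $(n,-1)$ of a fixed hyperbolic manifold $N$. If $h=1$, then $N$ is the exterior of the first link, and both tori $T^2\times\{\pm1\}$ are filled. If $h\geq2$, then $N$ is the exterior of the knot, and one of these two tori is filled. By (b), after discarding finitely many $n$, each $E_n'$ is hyperbolic and ${\rm vol}(E_n')$ takes each value only finitely often.

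\smallskip\noindent{\it Proof of (1).}
By Lemma \ref{lem:incompressible}, the kernel of $\pi_1(E_n')\to\langle A_n\rangle$ injects into $\pi_1(\Omega_n)$. Since $\pi_1(E_n')$ is not solvable, $\pi_1(\Omega_n)$ is not abelian.

Suppose $\Lambda_n$ were locally flat at a point $x$. Then $x$ would have a neighborhood $U$ with $\pi_1(U\setminus\Lambda_n)\cong\Z$. As $x$ is a limit point, any compact subset of $\Omega_n$ is carried into $U$ by some element of $\Delta_n$. So any two loops in $\Omega_n$ with a common base point would commute, a contradiction.

\smallskip\noindent{\it Proof of (2).}
The complement of a Jordan curve in $S^3$ is connected. So $M_n$ has one end, which has a neighborhood $Y_n\times(0,\infty)$. The fundamental group of this end is $\pi_1(Y_n)$. This group and its homomorphism to $\pi_1(M_n)$ are topological invariants of $M_n$, and the kernel is $\pi_1(\Omega_n)$. If $M_n$ were an $\R^2$-bundle over a surface, the base would be closed, and this kernel would be generated by the circle fiber. But $\pi_1(\Omega_n)$ is not abelian.

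\smallskip\noindent{\it Proof of (3).}
Since $\Lambda_n$ is connected, $\Omega_n$ is irreducible by Alexander's theorem. Hence so is $Y_n$, which is Haken by Lemma \ref{lem:incompressible}. By (c), ${\rm vol}(E_n')$ is the volume of one of the finitely many hyperbolic pieces of $Y_n$. So each homeomorphism type occurs only finitely often among the $Y_n$, and along a subsequence they are pairwise non-homeomorphic. By (d) the groups $\pi_1(Y_n)$ are then pairwise non-isomorphic. These are the fundamental groups of the ends, so the $M_n$ are pairwise non-homeomorphic.
\end{proof}

\begin{cor}\label{cor:components}
For $g$ and $\tau$ as in Theorem \ref{thm:main}, the quasi-Fuchsian representations of $\pi_1(S_g)$ with Toledo invariant $\tau$ form infinitely many connected components, even modulo ${\rm Aut}(\pi_1(S_g))$.
\end{cor}

\begin{proof}
The homeomorphism type of the ideal boundary is locally constant on the space of convex cocompact representations \cite[\S9]{GW}. It depends only on the image of the representation. Now apply Theorem A(3).
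\end{proof}

\begin{rem}
Any knot $\mathcal K$ can be made to appear in the limit set, with a genus that depends on $\mathcal K$. Tie $\mathcal K$ into each component of an admissible link, inside a small ball. An annulus whose core is a meridian then cuts off a copy of the exterior of $\mathcal K$ from $E'$. The meridian has infinite order by Lemma \ref{lem:incompressible}, and the ball lifts to $S^3$. So the group of $\mathcal K$ injects into $\pi_1(\Omega)$.
\end{rem}

Our necklaces need many wedges, and the surface they produce contributes nothing to the Toledo invariant. This leaves the following question.

\medskip
{\bf Question:} What is the least genus of a quasi-Fuchsian subgroup of $\PU$ with a wild limit set? In large genus, does every non-extremal Toledo invariant occur for such a group?

\end{document}
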